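# Elasticity in nearly-linear time: beam networks, trusses and finite elements on arbitrary geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a nearly-linear-time solver for systems of rigid bodies coupled by elastic joints, and derive three consequences. A network of $m$ Timoshenko beams, of total length $\ell$ and minimum thickness $t$, can be solved in time $\tilde O(m+\ell/t)$, for every topology, geometry and stiffness contrast between beams. Finite element systems of linear elasticity on well-shaped quasi-uniform meshes can be solved in nearly-linear time, with no dependence on the shape of the domain or its Korn constant. The same holds for stiffly connected simplicial trusses in two and three dimensions. We also show that a polynomial improvement in the dependence on slenderness would beat conjugate gradients on general sparse systems.

## 1. Introduction

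Scalar diffusion problems can be solved in nearly-linear time on any geometry, both on graphs [ST] and on well-shaped finite element meshes [BHV]. We prove corresponding theorems for elasticity. The obstacle is bending: a structure of diameter $D$ and thickness $t$ can be softer than its Laplacian by a factor of order $(D/t)^2$.

### 1.1 Previous results

**Beam networks.** Hauck, Målqvist and Rupp [HMR] discretize Timoshenko networks by a hybridizable discontinuous Galerkin (HDG) method and apply the two-level Schwarz preconditioner of [GHM]. The dynamic problem is treated in [HHMRS]. These analyses assume that the network is homogeneous and well connected at coarse scales. They bound iteration counts, with local and coarse problems solved exactly. The constants in [HMR] depend on global material bounds and a Friedrichs constant. Its spectral estimate is proved for the exact stiffness matrix and left open for the HDG matrix.

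**Trusses.** Building on Shklarski and Toledo [ShT], Daitch and Spielman [DS] solve well-shaped, stiffly connected planar trusses in time $\tilde O(n^{5/4})$. Kyng, Peng, Schwieterman and Zhang [KPSZ] obtain $\tilde O(k^{1/3}n^{5/3})$ for well-shaped tetrahedral trusses made of $k$ convex pieces of bounded aspect ratio. With fast matrix multiplication they report an exponent of about $1.46$ in $n$. Nested dissection takes $O(n^{\omega/2})$ in two dimensions and $O(n^{2\omega/3})$ in three, where $\omega$ is the matrix multiplication exponent (see [KPSZ]). Kyng and Zhang [KZ] show that unrestricted trusses are as hard as general linear systems.

**Solids.** Geometric multigrid is optimal for refinements of a fixed coarse mesh, but a complicated domain need not have a small coarse mesh. Spectral coarse spaces [SDHNPS] and the algebraic multigrid method of [KoS] have robust two-level convergence, without a nearly-linear bound on total work. Solvers for connection Laplacians [KLPSS] require unitary transport along edges, which fails for rigid motions.

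### 1.2 New results

Fix $d\in\{2,3\}$ and write $A[x]=x^\top Ax$. To *solve* a consistent system $Ax=f$ to accuracy $\eta\le 1/2$ means to find $\tilde x$ with $\|\tilde x-x\|_A\le\eta\|x\|_A$. Time counts exact real operations, including comparisons and rounding.

The notation $\tilde O$ hides a fixed power of the logarithm of the problem size ($N$ or $n$ below, taken to be at least 2). It hides no dependence on stiffness contrast. The algorithms are randomized and fail with probability at most the reciprocal of the problem size.

Let $\mathcal R$ be the space of infinitesimal rigid motions $X(p)=u+Wp$, where $W=\nabla X$ is skew. Put $|W|^2=\sum_{i<j}W_{ij}^2$, so that $|Wp|\le|W||p|$.

A **jointed structure** is a connected multigraph on $V\cup\{0\}$ with $m$ edges. Each *body* $v\in V$ has a reference point $p_v\in\mathbb R^d$ and an unknown $X_v\in\mathcal R$. The vertex $0$ is the *ground*, with $X_0=0$. Each *joint* $e=vw$ has a location $q_e\in\mathbb R^d$ and stiffnesses $a_e,b_e>0$. The energy is the positive definite form

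$$E[X]=\sum_{e=vw}\Big(a_e|X_v(q_e)-X_w(q_e)|^2+b_e|\nabla X_v-\nabla X_w|^2\Big).$$

An *arm* is a pair $(v,e)$ with $v\in V$ an endpoint of $e$. Choose $t>0$ such that $b_e\ge t^2a_e$ for all $e$, and set

$$N=m+\frac1t\sum_{\text{arms }(v,e)}|p_v-q_e|.$$

**Theorem 1.** *For every jointed structure one can construct, in time $m\operatorname{polylog}N$, a symmetric linear operator $Z$ that can be applied in time $\tilde O(N)$ and satisfies*

$$\frac{c}{\log N}E^{-1}\preceq Z\preceq E^{-1}$$

*for an absolute constant $c>0$. Hence $EX=f$ can be solved in time $\tilde O(N\log(1/\eta))$.*

**Beam networks.** We use the model of [HMR]. Straight beams in $\mathbb R^3$ are rigidly joined at nodes, and every component has a clamped node. A beam $e$ of length $h_e$ and direction $i$, with displacement $u$ and rotation $r$, has energy

$$\int_0^{h_e}\big(C_{\mathbf n}[u'+i\times r]+C_{\mathbf m}[r']\big)\,ds. \tag{1}$$

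Assume that along $e$,

$$\alpha_e\,\mathrm{Id}\preceq C_{\mathbf n}\preceq\Lambda\alpha_e\,\mathrm{Id},\qquad \beta_e\,\mathrm{Id}\preceq C_{\mathbf m}\preceq\Lambda\beta_e\,\mathrm{Id}.$$

The numbers $\alpha_e,\beta_e>0$ are arbitrary, and $\Lambda$ measures only variation and anisotropy within a single beam. The length $\sqrt{\beta_e/\alpha_e}$ plays the role of the radius of gyration. We call it the *thickness*.

**Theorem 2.** *Consider a network of $m$ beams with minimum thickness $t$, and put $N=m+\sum_eh_e/t$. Let $K$ be its exact nodal stiffness matrix, or the condensed HDG matrix of [HMR] with polynomial degree at least 3 and any positive stabilization parameters. Given $K$, the system $Kx=f$ can be solved in time $\tilde O(\sqrt\Lambda\,N\log(1/\eta))$.*

There is no assumption of homogeneity or quantitative connectivity, and beams may be arbitrarily short.

**Solids.** Let $\mathcal T_0$ be a conforming, shape-regular, quasi-uniform simplicial mesh, scaled to unit mesh size. Assume that it is connected through faces, where "face" means codimension one. The domain it covers is otherwise arbitrary. Let the Dirichlet boundary $\Gamma_D$ be a possibly empty union of closed boundary faces.

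Write $\nabla^su$ for the symmetric gradient. Assume that the elastic energy density on $T\in\mathcal T_0$ is $\simeq\mu_T|\nabla^su|^2$ with $\mu_T>0$. In this setting, hidden constants depend only on mesh quality, the fixed polynomial degree, and the constants in the stated hypotheses.

For conforming elements we use the quasi-monotonicity condition of [DSW], in the following form.

**(QM)** For each vertex $z$ of $\mathcal T_0$, every simplex $T\ni z$ starts a chain of face-adjacent simplices $T'\ni z$, all with $\mu_{T'}\gtrsim\mu_T$. If $z\notin\Gamma_D$, the chain ends at a simplex $T^*(z)$ depending only on $z$. If $z\in\Gamma_D$, it ends at a simplex with a Dirichlet face.

The mesh is *stiffly connected* [DS] if the simplices around each vertex are also connected through faces. For such meshes, (QM) is automatic when neighbouring $\mu_T$ are comparable.

**Theorem 3.** *The following elasticity systems with $n$ unknowns can be solved in time $\tilde O(n\log(1/\eta))$.*

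*(a) Symmetric discontinuous Galerkin systems on $\mathcal T_0$, for arbitrary $\mu_T>0$, whose matrix has $O(n)$ nonzeros and satisfies*

$$K[u]\simeq\sum_T\mu_T\|\nabla^su\|_T^2+\sum_F\mu_F\|[\![u]\!]\|_F^2. \tag{2}$$

*Here $F$ runs over interior and Dirichlet faces, and $\mu_F$ is the smallest adjacent $\mu_T$.*

*(b) Conforming Lagrange systems on any shape-regular conforming refinement of $\mathcal T_0$, however strongly graded, provided (QM) holds.*

The right side of (2) is the usual energy norm for interior penalty methods with harmonic weights.

**Corollary.** *Consider the pin-jointed truss formed by the edges of a stiffly connected mesh $\mathcal T_0$ with $n$ vertices, with bar stiffnesses within constant factors of each other. Its stiffness system can be solved in time $\tilde O(n\log(1/\eta))$, in both two and three dimensions.*

The last theorem explains the term $\sum_e h_e/t$.

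**Theorem 4.** *Let $M$ be an $n\times n$ matrix with $O(1)$ nonzeros per row and column and singular values in $[1/\kappa,1]$, where $\kappa\ge4$. In time $O(n)$ one can build a network of $O(n)$ beams with $\Lambda=1$, of either of the following types:*

1. *all beams are identical, with length $1$ and thickness $1/\kappa$;*
2. *every beam has thickness equal to its length, and all lengths lie in $[1/\kappa,1]$.*

*For any $c$, a vector $x$ with $|Mx-c|\le\eta|c|$ can then be found by $O(\log(1/\eta))$ network solves of accuracy $1/2$, plus $O(n)$ work per solve.*

Thus replacing $N$ by $m(N/m)^{1-\delta}$ in Theorem 2 would solve all these systems in time $\tilde O(n\kappa^{1-\delta})$. Conjugate gradients on the normal equations takes $\tilde O(n\kappa)$, and its dependence on $\kappa$ is optimal in the matrix-vector model [DEM]. Type 2 shows that the same barrier applies to replacing the minimum thickness by each beam's own thickness. These are reductions, not unconditional lower bounds.

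### 1.3 The idea

If all joints were at one point, $E$ would be a direct sum of graph Laplacians. Moving joints by a small fraction of $t$ barely changes $E$. So inside a cube of that size, Laplacian algorithms can eliminate all interior bodies.

To continue, **multiply every rotational stiffness by 4**. This doubles $t$, so the cubes may double in size, and the bound on the number of bodies crossing their boundaries halves. The price is a factor 4 in condition number, which two Chebyshev steps repay. Two recursive calls on a problem of half the size give nearly-linear work. The balance is exact, so every other loss must be $1+O(1/\log N)$ per level.

This stiffening recursion is the new ingredient. It uses recursive Chebyshev preconditioning [AV, ST], randomly shifted grids [A], approximate Schur complements [DKPRS], and auxiliary spaces [X]. Edge energies with rotational unknowns also appear in [KoS].

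## 2. Tools

Write $A\approx_\epsilon B$ if $\mathrm e^{-\epsilon}B\preceq A\preceq \mathrm e^\epsilon B$. Call a symmetric $Z$ a *$\kappa$-inverse* of $A\succ0$ if $\kappa^{-1}A^{-1}\preceq Z\preceq A^{-1}$. Since inversion reverses order,

$$c_1B\preceq A\preceq c_2B,\quad Z\text{ a }\kappa\text{-inverse of }B\quad\Longrightarrow\quad Z/c_2\text{ is a }(\kappa c_2/c_1)\text{-inverse of }A. \tag{3}$$

We also use the following consequence of the triangle inequality, for $\theta\ge0$:

$$(x+\theta y)^2+y^2\le(1+\theta)^2(x^2+y^2)\le \mathrm e^{2\theta}(x^2+y^2). \tag{4}$$

A *Laplacian* is a form $L[x]=\sum w_{uv}|x_u-x_v|^2$ with positive edge weights. Scalar forms and operators act coordinatewise on vector-valued arguments, which preserves inequalities between forms.

**Lemma 5 (two Chebyshev steps).** *If $Z$ is a $\kappa$-inverse of $A$ and $\nu=1+1/\kappa$, then $4\nu^{-2}(\nu Z-ZAZ)$ is a $(\kappa/4+1)$-inverse of $A$.*

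*Proof.* The eigenvalues of $A^{1/2}ZA^{1/2}$ lie in $[1/\kappa,1]$. The map $\lambda\mapsto4\lambda(\nu-\lambda)/\nu^2$ sends this interval into $[4\kappa/(\kappa+1)^2,1]$. Finally, $(\kappa+1)^2/(4\kappa)\le\kappa/4+1$. ∎

For a family $X=(X_v)$, write $X(c)=(X_v(c))_v$ and $\nabla X=(\nabla X_v)_v$.

**Lemma 6 (moving joints).** *Let $A,B$ be Laplacians with $B\succeq\ell^2A$, and put $F_c[X]=A[X(c)]+B[\nabla X]$. If $|c-c'|\le\epsilon\ell$, then $F_c\approx_{2\epsilon}F_{c'}$.*

*Proof.* We have $X(c')=X(c)+\nabla X\,(c'-c)$ and

$$A[\nabla X\,(c'-c)]\le|c'-c|^2A[\nabla X]\le\epsilon^2B[\nabla X].$$

Apply the triangle inequality for $A[\cdot]^{1/2}$ and then (4). Exchanging $c$ and $c'$ gives the other bound. ∎

We use two published algorithms. In both, $L$ is the Laplacian of a connected multigraph with $k$ edges and arbitrary positive weights, and the failure probability is at most $\delta$.

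**(F1)** [KS]. Let $L_0$ be $L$ with the row and column of one vertex deleted. One can construct a symmetric operator $D$ with $(1-\gamma)L_0^{-1}\preceq D\preceq(1+\gamma)L_0^{-1}$. Constructing and applying $D$ each take time $k\operatorname{polylog}(k/(\gamma\delta))$. This is approximate Cholesky factorization followed by $O(\log(1/\gamma))$ Richardson steps.

**(F2)** [DKPRS, Theorem 2.3]. Let $S$ be the Schur complement of $L$ onto a vertex set $T$, and let $\epsilon\le1/2$. In time $k\epsilon^{-2}\operatorname{polylog}(k/\delta)$ one can compute a Laplacian $L'\approx_\epsilon S$ on $T$ with $O(|T|\epsilon^{-2}\log(k/\delta))$ edges.

The next lemma combines them without introducing any dependence on the weights.

**Lemma 7 (elimination).** *Let $L$ be a Laplacian with $k\ge1$ edges on $I\sqcup T$, every component of which meets $T$. Let $\epsilon,\delta\le1/2$. With probability $1-\delta$ one can construct a Laplacian $L'$ on $T$, a linear map $H:\mathbb R^T\to\mathbb R^I$, and an operator $D\succ0$ such that*

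$$\hat L[x]:=D^{-1}[x_I-Hx_T]+L'[x_T]$$

*satisfies $\hat L\approx_\epsilon L$. The graph of $L'$ has $O((|T|-1)\epsilon^{-2}\log(k/\delta))$ edges. The construction, and each application of $H$, $H^\top$ or $D$, takes time $k\epsilon^{-2}\operatorname{polylog}(k/(\epsilon\delta))$.*

*Proof.* Ignore isolated vertices of $T$. With $H_*=-L_{II}^{-1}L_{IT}$ and $S$ the Schur complement onto $T$,

$$L[x]=L_{II}[x_I-H_*x_T]+S[x_T]. \tag{5}$$

Contract $T$ to one vertex. The resulting graph is connected, so (F1) gives $D$ for $L_{II}$ with $\gamma=\epsilon/(4k)$. Applying (F2) to each component of $L$, with failure probability $\delta/(2k)$, gives $L'\approx_{\epsilon/2}S$.

Take a maximum-weight spanning tree of the contracted graph. In the original graph it is a forest, each of whose trees contains exactly one vertex of $T$. Let $\rho(v)\in T$ be that vertex for the tree containing $v$, and put $(H_0z)_v=z_{\rho(v)}$.

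Suppose an edge $uv$ has $\rho(u)\ne\rho(v)$. Together with two forest paths it forms a path from $\rho(u)$ to $\rho(v)$. By maximality of the tree, $uv$ is a lightest edge of this path. Cauchy–Schwarz along the path, applied to the vector $(H_*z,z)$, gives

$$w_{uv}(z_{\rho(u)}-z_{\rho(v)})^2\le kS[z].$$

Summing over edges and using (5),

$$L_{II}[(H_0-H_*)z]\le L[(H_0z,z)]\le k^2S[z].$$

Now set $H=H_0-D(L_{II}H_0+L_{IT})$. Then $H-H_*=(\mathrm{Id}-DL_{II})(H_0-H_*)$, so

$$L_{II}[(H-H_*)z]\le(\epsilon/4)^2S[z].$$

By (4), replacing $H_*$ by $H$ in (5) changes the form by a factor within $\mathrm e^{\pm\epsilon/2}$. Replacing $L_{II}$ by $D^{-1}$ and $S$ by $L'$ costs one more such factor. ∎

## 3. Proof of Theorem 1

Rescale lengths so that $t=1$. Let $J$ be the least positive integer with $2^{J-1}>16dJ^2N$, and put $\epsilon=1/(8J)$. Then $J=O(\log N)$ and $2^J=\tilde O(N)$.

### Step 1. Nested grids

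For $0\le j\le J$, take nested dyadic grids of half-open cubes, with cubes of diameter $2^j\epsilon$ at level $j$. Shift all grids by one vector chosen uniformly in a cube of level $J$.

An arm $(v,e)$ is *cut at level $j$* if $p_v$ and $q_e$ lie in different cubes of that level. By a union bound over coordinates, this has probability at most $d|p_v-q_e|/(2^j\epsilon)$. The number $k_j$ of cut arms therefore satisfies $\mathbb E[2^jk_j]\le8dJN$. By Markov's inequality,

$$\sum_{j=0}^{J-1}2^jk_j\le16dJ^2N \tag{6}$$

holds with probability at least $1/2$. This condition can be checked, so $O(\log N)$ trials find such a shift except with probability $1/(2N)$. Fix it. The choice of $J$ forces $k_{J-1}=0$.

Let $V_0=V$, and let $V_{j+1}$ be the set of bodies with an arm cut at level $j$. Since the grids are nested,

$$V_0\supseteq V_1\supseteq\dots\supseteq V_J=\emptyset.$$

For a cube $Q$ of level $j$, let $c_Q$ be its centre and $V(Q)$ the set of bodies with a joint in $Q$. We only consider cubes that contain a joint. Put

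$$I_Q=V(Q)\cap(V_j\setminus V_{j+1}),\qquad T_Q=(V(Q)\cap V_{j+1})\cup\{0\}.$$

A body with no cut arm has all its joints in one cube. Hence the sets $I_Q$ partition $V_j\setminus V_{j+1}$. A body with $s\ge1$ cut arms has joints in at most $s+1\le2s$ cubes. Hence

$$\sum_{Q\text{ of level }j}(|T_Q|-1)\le2k_j. \tag{7}$$

### Step 2. A chain of stiffer and smaller structures

We construct positive definite forms on $\mathcal R^{V_j}$,

$$E_j[X]=\sum_{Q\text{ of level }j}\big(A_Q[X(c_Q)]+B_Q[\nabla X]\big),$$

where $A_Q,B_Q$ are Laplacians on $I_Q\cup T_Q$ satisfying

$$B_Q\succeq4^jA_Q. \tag{8}$$

At level $0$, let $A_Q$ and $B_Q$ consist of the joints in $Q$, with weights $a_e$ and $b_e$ respectively. Then (8) holds. Lemma 6, applied to each joint, gives $E_0\approx_{2\epsilon}E$.

Suppose $E_j$ has been constructed, with $j<J$.

*Eliminate.* Every component of $A_Q$ meets $T_Q$, since otherwise a common translation of that component would have zero $E_j$-energy. The same holds for $B_Q$, using a common rotation about $c_Q$.

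Apply Lemma 7 to both Laplacians, with $\delta=1/(4JN^2)$. Laplacians without edges need no treatment. There are at most $2mJ$ applications in all, so they all succeed except with probability $1/(2N)$. Scale the two outputs by $\mathrm e^{-\epsilon}$ and $\mathrm e^{\epsilon}$ respectively, so that

$$\mathrm e^{-2\epsilon}A_Q\preceq\hat A_Q\preceq A_Q,\qquad B_Q\preceq\hat B_Q\preceq \mathrm e^{2\epsilon}B_Q.$$

Thus $\hat B_Q\succeq4^j\hat A_Q$. Minimizing over the variables in $I_Q$ yields the sparse Laplacians $A'_Q,B'_Q$ on $T_Q$ and preserves this inequality:

$$B'_Q\succeq4^jA'_Q. \tag{9}$$

Define $\hat E_j$ and $E'_j$ by the formula for $E_j$, using the hatted and primed forms respectively. Then $\hat E_j\approx_{2\epsilon}E_j$. By Lemma 7,

$$\hat E_j[X]=D_j^{-1}[y]+E'_j[X'],\qquad X'=X|_{V_{j+1}}.$$

Here $D_j$ is the direct sum of the rescaled operators $D$, and $y$ collects the vectors

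$$X_{I_Q}(c_Q)-H^A_QX_{T_Q}(c_Q),\qquad \nabla X_{I_Q}-H^B_Q\nabla X_{T_Q}.$$

A rigid motion is determined by its gradient and its value at one point, and the sets $I_Q$ partition the eliminated bodies. So $U_j:(y,X')\mapsto X$ is a linear bijection. It follows that $E'_j\succ0$ and

$$\hat E_j^{-1}=U_j\begin{pmatrix}D_j&0\\0&(E'_j)^{-1}\end{pmatrix}U_j^\top. \tag{10}$$

*Stiffen and merge.* For a cube $P$ of level $j+1$, sum over its children $Q$:

$$A_P=\sum_{Q\subset P}A'_Q,\qquad B_P=4\sum_{Q\subset P}B'_Q.$$

These are Laplacians on $(V(P)\cap V_{j+1})\cup\{0\}=I_P\cup T_P$. By (9), they satisfy (8) at level $j+1$.

Since $|c_Q-c_P|\le2^j\epsilon$, Lemma 6 and (9) show that moving every $c_Q$ to $c_P$ changes $E'_j$ by a factor within $\mathrm e^{\pm2\epsilon}$. Multiplying the rotational terms by 4 then gives

$$\mathrm e^{-2\epsilon}E'_j\preceq E_{j+1}\preceq4\mathrm e^{2\epsilon}E'_j. \tag{11}$$

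In particular $E_{j+1}\succ0$, which completes the induction.

### Step 3. The recursive inverse

Put $\kappa_j=(J-j)\mathrm e^{8\epsilon(J-j)}$. We define a $\kappa_j$-inverse $Z_j$ of $E_j$ by downward induction.

Since $V_J=\emptyset$, formula (10) gives $\hat E_{J-1}^{-1}$ explicitly. By (3), we may take $Z_{J-1}=\mathrm e^{-2\epsilon}\hat E_{J-1}^{-1}$.

Given $Z_{j+1}$, relations (3) and (11) show that $\mathrm e^{-2\epsilon}Z_{j+1}$ is a $4\mathrm e^{4\epsilon}\kappa_{j+1}$-inverse of $E'_j$. Lemma 5 turns it into an $(\mathrm e^{4\epsilon}\kappa_{j+1}+1)$-inverse $Y_j$ of $E'_j$. Set

$$Z_j=\mathrm e^{-2\epsilon}\,U_j\begin{pmatrix}D_j&0\\0&Y_j\end{pmatrix}U_j^\top.$$

By (10) and (3), this is a $\kappa$-inverse of $E_j$ with

$$\kappa=\mathrm e^{4\epsilon}(\mathrm e^{4\epsilon}\kappa_{j+1}+1)\le \mathrm e^{8\epsilon}(\kappa_{j+1}+1)\le\kappa_j.$$

Finally $\kappa_0=\mathrm eJ$ and $\mathrm e^{1+4\epsilon}\le5$. Hence $Z=\mathrm e^{-2\epsilon}Z_0$ is a $5J$-inverse of $E$.

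### Step 4. Cost

Let $m_j$ be the total number of edges in the Laplacians of level $j$. Then $m_0=2m$. By Lemma 7 and (7), $m_{j+1}=\tilde O(k_j)$. Since $k_j\le2m$, constructing all levels takes time $m\operatorname{polylog}N$.

One application of $Z_j$ uses each of $U_j^\top$, $D_j$, $E'_j$ and $U_j$ once, at total cost $\tilde O(1+m_j+m_{j+1})$. It also applies $Z_{j+1}$ twice, unless $j=J-1$. Level $j$ is therefore visited $2^j$ times. By (6), the total cost is

$$\tilde O\Big(\sum_{j<J}2^j(1+m_j+m_{j+1})\Big)=\tilde O\Big(2^J+m+\sum_{j<J}2^jk_j\Big)=\tilde O(N).$$

Conjugate gradients preconditioned by $Z$ reaches accuracy $\eta$ in $O(\sqrt J\log(1/\eta))$ steps. ∎

### Two ways to use the preconditioner

**Auxiliary unknowns.** Split the coordinates as $X=(u,w)$ and let $S[u]=\min_wE[u,w]$. Then $S^{-1}=(E^{-1})_{uu}$, so $Z_{uu}$ is a $5J$-inverse of $S$. If $c_1S\preceq K\preceq c_2S$, then $Z_{uu}$ preconditions $K$ with condition number at most $5Jc_2/c_1$.

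**Floating structures.** Suppose the bodies are connected but there is no joint to the ground. Add one at a body $v$, obtaining $E^+$. If a load $f$ annihilates common rigid motions, subtracting $X_v$ from all bodies shows that

$$f^\top(E^+)^{-1}f=\max_X\big(2f^\top X-E^+[X]\big)=\max_X\big(2f^\top X-E[X]\big).$$

So, with $Z$ built for $E^+$, the same comparison holds between $f^\top Z_{uu}f$ and $f^\top K^\dagger f$ for all $f$ in the range of $K$. This bounds the nonzero spectrum of $K^{1/2}Z_{uu}K^{1/2}$, which suffices for conjugate gradients on a consistent system.

## 4. Beam networks: proof of Theorem 2

Let $K_e$ be the minimum of (1) for prescribed end values. Let $K_e^0$ be the same form for the constant coefficients $\alpha_e\mathrm{Id}$ and $\beta_e\mathrm{Id}$. Comparing integrands gives

$$K_e^0\preceq K_e\preceq\Lambda K_e^0. \tag{12}$$

**Lemma 8.** *The form $K_e^0$ is exactly the condensed energy of one rigid body attached to the two end nodes by two joints. The joints lie at the two Gauss points of the beam and have stiffnesses $a=2\alpha_e/h_e$ and $b=2\beta_e/h_e$.*

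*Proof.* Let $p(s)$ parametrize the beam from node $v$ to node $w$ by arclength. Encode $(u(s),r(s))$ by the rigid motion

$$X_s(p)=u(s)+r(s)\times(p-p(s)).$$

Its $s$-derivative satisfies $\dot X_s(p(s))=u'+i\times r$ and $|\nabla\dot X_s|=|r'|$. So the energy is $\int G_s[\dot X_s]\,ds$, where

$$G_s[Y]=\alpha_e|Y(p(s))|^2+\beta_e|\nabla Y|^2.$$

Minimizing subject to $\int\dot X_s\,ds=X_w-X_v$ makes $G_s\dot X_s$ constant. Hence

$$K^0_e=\Big(\int_0^{h_e}G_s^{-1}ds\Big)^{-1}[X_w-X_v].$$

The coordinate change $(Y(0),\nabla Y)\mapsto(Y(p(s)),\nabla Y)$ turns $G_s$ into a constant diagonal form, and its inverse is affine in $s$. So $G_s^{-1}$ is a quadratic polynomial in $s$, and two-point Gauss quadrature is exact:

$$\int_0^{h_e} G_s^{-1}ds=\frac{h_e}2\big(G_{s_1}^{-1}+G_{s_2}^{-1}\big).$$

The same minimization formula for a sum of two terms gives

$$K_e^0=\min_{Y\in\mathcal R}\frac2{h_e}\big(G_{s_1}[Y-X_v]+G_{s_2}[X_w-Y]\big).\qquad∎$$

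**Lemma 9.** *For polynomial degree at least 3 and any stabilization $\tau>0$, the condensed HDG edge form $\bar K_e$ also satisfies (12).*

*Proof.* Let $(\cdot,\cdot)$ be the $L^2$ product on the beam, $\langle\cdot,\cdot\rangle$ the sum over its endpoints, and $\nu=\pm1$ the outward normal. For end data $\hat u,\hat r$ and polynomials $u,r,\mathbf n,\mathbf m$, define

$$\begin{aligned}\Phi={}&-(C_{\mathbf n}^{-1}\mathbf n,\mathbf n)-(C_{\mathbf m}^{-1}\mathbf m,\mathbf m)\\&+2\big[(u,\mathbf n')-(i\times r,\mathbf n)+(r,\mathbf m')-\langle\hat u,\mathbf n\nu\rangle-\langle\hat r,\mathbf m\nu\rangle\big]\\&+\tau\langle u-\hat u,u-\hat u\rangle+\tau\langle r-\hat r,r-\hat r\rangle.\end{aligned}$$

The four unloaded local equations of [HMR, §3.2] are the stationarity conditions of $\Phi$ in $\mathbf n,\mathbf m,u,r$. They have a unique solution, as proved there. By Euler's identity for quadratic forms, the stationary value is

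$$-\langle\mathbf n\nu+\tau(u-\hat u),\hat u\rangle-\langle\mathbf m\nu+\tau(r-\hat r),\hat r\rangle,$$

which is the definition of $\bar K_e[\hat u,\hat r]$.

The function $\Phi$ is convex in $(u,r)$ and concave in $(\mathbf n,\mathbf m)$. Hence $\bar K_e=\min_{u,r}\max_{\mathbf n,\mathbf m}\Phi$, and $\bar K_e$ is increasing in $C_{\mathbf n}$ and $C_{\mathbf m}$.

For constant coefficients, the exact unloaded solution has $\mathbf n$ constant, $\mathbf m$ linear, $r$ quadratic and $u$ cubic. It therefore solves the discrete equations with vanishing stabilization terms, so $\bar K_e=K_e$ in this case. Comparing with the constant lower and upper coefficient bounds proves the claim. ∎

To prove Theorem 2, take one body at each free node and identify all clamped nodes with the ground. Insert the body of Lemma 8 into each beam, with reference point at the midpoint. There are $2m$ joints, each with $b/a\ge t^2$. The arms belonging to beam $e$ have total length at most $h_e$, so the structure has size at most $2N$.

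Minimizing its energy over the inserted bodies gives $K^0=\sum_eK_e^0$. By (12) and Lemma 9, $K^0\preceq K\preceq\Lambda K^0$. Theorem 1, with auxiliary unknowns, completes the proof. ∎

## 5. Solids and trusses: proof of Theorem 3

Unlabelled norms are $L^2$ norms. For $T\in\mathcal T_0$, let $Y_T$ be the $L^2(T)$ projection of $u$ onto $\mathcal R$. Korn's inequality and the trace theorem on a single shape-regular simplex give

$$\|u-Y_T\|_{H^1(T)}+\|u-Y_T\|_{\partial T}\lesssim\|\nabla^su\|_T. \tag{13}$$

A skew matrix is determined by its action on a hyperplane. So for a face $F$ of $\mathcal T_0$ with barycentre $q_F$, and for $Y\in\mathcal R$,

$$\|Y\|_F^2\simeq|Y(q_F)|^2+|\nabla Y|^2. \tag{14}$$

When $\Gamma_D$ is empty, the structures below are floating and are handled as in Section 3.

**Part (a).** Write $u|_T=Y_T+w_T$. For a face $F$ of $T$ we have $\mu_F\le\mu_T$, so (13) gives $\mu_F\|w_T\|_F^2\lesssim\mu_T\|\nabla^sw_T\|_T^2$. The triangle inequality, used in both directions, turns (2) into

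$$K[u]\simeq\sum_T\mu_T\|\nabla^sw_T\|_T^2+\sum_{F}\mu_F\|Y_T-Y_{T'}\|_F^2.$$

In the second sum, $T,T'$ are the simplices adjacent to $F$, with $Y_{T'}=0$ on Dirichlet faces.

The first sum is positive definite in $w$ and block diagonal with blocks of bounded size, so it can be inverted in linear time. By (14), the second is equivalent to the energy of a jointed structure with one body at the barycentre of each simplex and a joint at each $q_F$, with $a=b=\mu_F$. Here $t=1$ and $N=O(n)$. Apply Theorem 1.

**Part (b).** Take a body at each Lagrange node $p_i$ of the refined mesh, with

$$X_i(p)=u(p_i)+W_i(p-p_i).$$

Identify the nodes on $\Gamma_D$ with the ground. In each fine simplex $\sigma\subset T$, of diameter $h_\sigma$, choose one node $o$. Join it to every other node $i$ of $\sigma$ by a joint at $p_i$ with $a=b=\mu_Th_\sigma^{d-2}$. Discard joints from the ground to itself. Again $t=1$ and $N=O(n)$. It suffices to prove

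$$K[u]\simeq\min_WE[u,W]. \tag{15}$$

For $g(p)=u(p)-W_op$, we have $X_i(p_i)-X_o(p_i)=g(p_i)-g(p_o)$. By scaling and equivalence of norms on polynomials modulo constants, the energy of the joints of $\sigma$ satisfies

$$E_\sigma\simeq\mu_T\Big(\|\nabla u-W_o\|_\sigma^2+h_\sigma^{d-2}\sum_{i\in\sigma}|W_i-W_o|^2\Big). \tag{16}$$

Since $W_o$ is skew, $\|\nabla u-W_o\|_\sigma\ge\|\nabla^su\|_\sigma$. Thus $E[u,W]\gtrsim K[u]$ for every $W$.

For the converse, let $W(p)$ be the continuous skew field that is affine on each simplex of $\mathcal T_0$ and has vertex values

$$W(z)=\begin{cases}\nabla Y_{T^*(z)},&z\notin\Gamma_D,\\0,&z\in\Gamma_D.\end{cases}$$

It vanishes on $\Gamma_D$, so $W_i=W(p_i)$ is admissible. Put $\delta_T=\max_z|W(z)-\nabla Y_T|$, where $z$ ranges over the vertices of $T$. For $\sigma\subset T$ we have $|W_o-\nabla Y_T|\le\delta_T$ and $|W_i-W_o|\lesssim h_\sigma\delta_T$. Since $\sum_{\sigma\subset T}h_\sigma^d\lesssim1$, estimates (13) and (16) give

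$$\sum_{\sigma\subset T}E_\sigma\lesssim\mu_T\big(\|\nabla^su\|_T^2+\delta_T^2\big). \tag{17}$$

If $T'$ and $T''$ share a face, then continuity of $u$, (13) and (14) give

$$|\nabla Y_{T'}-\nabla Y_{T''}|\lesssim\|\nabla^su\|_{T'}+\|\nabla^su\|_{T''}.$$

If $T'$ has a Dirichlet face, they give $|\nabla Y_{T'}|\lesssim\|\nabla^su\|_{T'}$.

Sum these estimates along the chains in (QM). The chains can be taken of bounded length, because only $O(1)$ simplices meet at a vertex. We obtain

$$\mu_T\delta_T^2\lesssim\sum_{T':\,T'\cap T\ne\emptyset}\mu_{T'}\|\nabla^su\|_{T'}^2.$$

Insert this into (17) and sum over $T$. This proves (15). ∎

**Proof of the corollary.** Interpolate the nodal displacements linearly. A bar of length $h$, direction $i$ and stiffness $\gamma$ has energy $\gamma h\,(i^\top\nabla^su\,i)^2$, evaluated in any simplex containing it.

The values $i^\top Si$ over the edge directions of a simplex determine a symmetric matrix $S$, with uniform constants for shape-regular simplices. Every bar lies in at least one and at most $O(1)$ simplices. Hence the truss energy is $\simeq\sum_T\|\nabla^su\|_T^2$. The preconditioner of part (b), with $\mu_T=1$, therefore applies. ∎

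## 6. The slenderness barrier: proof of Theorem 4

The reduction follows the idea of encoding linear equations by trusses [KZ]. The point here is that both size and conditioning change only by constant factors.

**Step 1. Three unknowns per equation.** Let $j(i,1),\dots,j(i,s_i)$ be the nonzero positions in row $i$ of $M$. Introduce partial sums $y_{ik}$, with $y_{i0}=0$, and the equations

$$y_{ik}-y_{i,k-1}-M_{i,j(i,k)}x_{j(i,k)}=0\quad(1\le k\le s_i),\qquad y_{i,s_i}=c_i.$$

Give the $x$-unknowns colour 1, and give $y_{ik}$ colour 2 or 3 according to the parity of $k$. Each equation $\rho$ contains at most one unknown of each colour. Its coefficients thus form a vector in $\mathbb R^3$, of norm between $1$ and $\sqrt3$. Normalize this vector to a unit vector $g_\rho$.

Call the resulting square system $\hat Mz=\hat c$, where $z=(x,y)$. Each unknown occurs in $O(1)$ equations, and $|\hat c|=|c|$. Telescoping gives $|Mx-c|\lesssim|\hat Mz-\hat c|$. It also gives $|Mx|\lesssim|\hat Mz|$ and $|y|\lesssim|x|+|\hat Mz|$. Hence

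$$|z|\lesssim\kappa|\hat Mz|. \tag{18}$$

**Step 2. A truss with unit bars.** Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the coordinate vectors. Distinct nodes may share a position, and members interact only through common nodes.

- For each unknown $j$, of colour $a(j)$, put a free node at $\mathbf e_{a(j)}$. Join it to clamped nodes at $\mathbf e_{a(j)}+\mathbf e_b$ for both $b\ne a(j)$. Identify $z_j$ with the displacement component $u_j\cdot\mathbf e_{a(j)}$.
- For each equation $\rho$, put a free node at the origin. Join it to the nodes of its unknowns, to a clamped node at $\mathbf e_a$ for each missing colour $a$, and to a clamped node at $g_\rho$.

Let $\zeta_\rho\in\mathbb R^3$ list the unknowns of $\rho$ by colour, with zeros for missing colours. The sum of squared bar elongations is

$$\mathcal G[u]=\sum_j|u_j-z_j\mathbf e_{a(j)}|^2+\sum_\rho\big(|u_\rho-\zeta_\rho|^2+(g_\rho\cdot u_\rho)^2\big).$$

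For fixed $z$, its minimum is $P[z]:=\frac12\sum_\rho(g_\rho\cdot\zeta_\rho)^2=\frac12|\hat Mz|^2$. By (18),

$$|u|^2\lesssim\mathcal G[u]+|z|^2\lesssim\kappa^2\mathcal G[u]. \tag{19}$$

**Step 3. Replace bars by beams.** For type 1, replace each bar by one beam with $\alpha=1$ and $\beta=\kappa^{-2}$. For type 2, use three collinear beams of lengths $h=1/\kappa,\ 1-2/\kappa,\ 1/\kappa$, with $\alpha=3h$ and $\beta=3h^3$. In both cases $\int_0^1\alpha^{-1}ds=1$.

Let $\Delta$ be the difference of the end displacements of a bar with direction $i$, and let $\Delta^\perp$ be its transverse part. Since $i\cdot(u'+i\times r)=i\cdot u'$, Cauchy–Schwarz shows that the beam energy is at least $(i\cdot\Delta)^2$.

For an upper bound, take a function $\phi$ with $\phi(0)=\phi(1)=0$ and $\int_0^1\phi=1$, and set

$$r=\phi\,(i\times\Delta),\qquad u'=\alpha^{-1}(i\cdot\Delta)\,i+\phi\,\Delta^\perp.$$

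The end rotations vanish, and the energy is $(i\cdot\Delta)^2+|\Delta^\perp|^2\int\beta(\phi')^2$.

For type 1 choose $\phi=6s(1-s)$. For type 2 choose the trapezoidal function that is constant on the middle beam, whose height is at most $4/3$. In both cases $\int\beta(\phi')^2\le12\kappa^{-2}$.

The degrees are bounded. So the minimum network energy for given truss displacements lies between $\mathcal G[u]$ and $\mathcal G[u]+O(\kappa^{-2})|u|^2$. By (19), the Schur complement $S$ of the network stiffness matrix onto $z$ satisfies

$$P\preceq S\preceq C_0P$$

for a constant $C_0\ge1$.

**Step 4. Iterate.** A constant number of refinement steps improves accuracy $1/2$ to $\gamma=1/(2C_0)$. Solving the network with a load $g$ on the $z$-coordinates then gives $\tilde z$ with

$$\|\tilde z-S^{-1}g\|_S\le\gamma\|S^{-1}g\|_S.$$

Start from $z=0$. Repeatedly take $g=\frac12\hat M^\top(\hat c-\hat Mz)$ and replace $z$ by $z+\tilde z$.

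If $\xi$ is the current error, then $g=P\xi$. The spectrum of $S^{-1}P$ lies in $[1/C_0,1]$, so the new error has $P$-norm at most

$$\|(\mathrm{Id}-S^{-1}P)\xi\|_P+\gamma\|S^{-1}P\xi\|_S\le\Big(1-\frac1{2C_0}\Big)\|\xi\|_P.$$

Since $\|\xi\|_P=|\hat Mz-\hat c|/\sqrt2$, Step 1 gives $|Mx-c|\le\eta|c|$ after $O(\log(1/\eta))$ iterations. ∎

## 7. Scope

The results are bounds on arithmetic complexity. We have not analysed rounding errors, optimized the logarithmic factors, or implemented the algorithm. Theorem 3 is not uniform in the incompressible limit, and it needs a quasi-uniform mesh resolving the geometry, although part (b) allows arbitrary shape-regular refinement of that mesh. The networks in Theorem 4 overlap in space, so a better dependence on slenderness may be possible for non-overlapping beams.
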